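\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\KV}{K(\mathcal{V}(k))}
\newcommand{\KS}{K(\mathcal{S}t(k))}
\newcommand{\KM}{K(\mathrm{Chow}(k))}
\newcommand{\MM}{\widehat{\mathcal{M}}(k)}

\begin{document}

\title{\textbf{Irrational zeta functions in the Grothendieck ring of stacks}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, over every field, Kapranov's zeta function of a variety can fail to be rational in the Grothendieck ring of Artin stacks and in the completed Grothendieck ring of varieties. Over a perfect field the same holds in the Grothendieck ring of integral Chow motives, with the characteristic inverted. This happens for every smooth projective surface with torsion in its $\ell$-adic cohomology, for instance for every complex Enriques surface. The proof rests on the growth of torsion in Hilbert schemes of points: if the cohomology of a surface $S$ has an element of order $\ell^{e}>1$, then that of $S^{[\ell^{v}]}$ has an element of order $\ell^{e+v}$.
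\end{abstract}

\tableofcontents

\section{Introduction}

The motivic zeta function of a quasi-projective variety $X$ over a field $k$ is the series
$$Z_{X}(t)=\sum_{n\geq 0}[\Sym^{n}X]\,t^{n},$$
with coefficients in the Grothendieck ring of varieties. Kapranov introduced it in \cite{ka} as a universal form of the Hasse--Weil zeta function. He proved that it is rational for curves with a rational point, and raised the question in higher dimension. The answer depends on the ring in which the coefficients are read, so the problem can be put as follows: \emph{how far must one go from the Grothendieck ring of varieties before all zeta functions become rational?}

Larsen and Lunts showed that rationality fails in the Grothendieck ring of complex varieties \cite{ll1}, and that for a smooth projective surface it holds there exactly in Kodaira dimension $-\infty$ \cite{ll2}. Their invariants vanish on the class $\LL$ of the affine line, and Denef and Loeser conjectured that inverting $\LL$ restores rationality \cite[Conj. 7.5.1]{dl}. Larsen and Lunts later disproved this with a K3 surface over $\QQ$ \cite{ll3}. On the other side, $Z_{X}$ is rational over the Grothendieck ring of Chow motives with \emph{rational} coefficients as soon as the motive of $X$ is finite dimensional, which is conjectured always to be the case (see \cite{an}).

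Three rings in common use lie beyond the inversion of $\LL$. The first is the Grothendieck ring of stacks $\KS$, in which all the classes $\LL^{i}-1$ are inverted as well \cite{to,ek}. The second is the dimensional completion $\MM$, where motivic integrals take their values. The third is the Grothendieck ring $\KM$ of Chow motives with \emph{integral} coefficients, in which only the characteristic is inverted (see \S\ref{rings} for the definitions). To our knowledge the question had not been decided in any of them. Our main theorem settles it in all three.

\begin{thm}\label{ti}
Let $S$ be a smooth, projective, geometrically connected surface over a field $k$. Assume that $H^{*}(S_{\bar k},\ZZ_{\ell})$ has non-zero torsion for some prime $\ell$ invertible in $k$. Let $R$ be $\KS$, $\MM$ or, when $k$ is perfect, $\KM$. Then $Z_{S}$ is not rational over $R$: there is no $B\in R[t]$ with $B(0)=1$ such that $B\,Z_{S}$ is a polynomial. Such surfaces exist over every field.
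\end{thm}

We prove more precisely that $Z_{S}$ satisfies no non-degenerate algebraic equation, and that it is not determinantally rational in the sense of \cite{ll2} (Theorem \ref{t1}). The theorem applies to complex Enriques surfaces and to the classical Godeaux surface. It also applies to surfaces whose rational motive is that of a ruled surface (\S\ref{examples}).

As in the work of Larsen and Lunts, we replace symmetric powers by the Hilbert schemes $S^{[n]}$, which are smooth. G\"ottsche's formula \cite{go} expresses their classes in terms of $Z_{S}$. The new ingredient is Proposition \ref{torsion}, which produces torsion classes of unbounded order on the $S^{[n]}$. They are the differences $[D^{[n]}]-[D'^{[n]}]$, where $D$ and $D'$ are curves on $S$ whose classes differ by torsion. We bound their order from below by pairing them with a power of a class of degree two. This uses a fact familiar from Browder's work on the Bockstein spectral sequence \cite{br}: taking an $\ell$-th power allows a class to be lifted one step further.

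To exploit this torsion we use invariants $\mu_{r}$ which see the Betti numbers and the cyclic summands of order at least $\ell^{r}$. Over $\mathbb{C}$ they are specializations of the integral cohomological invariant of Ekedahl \cite{ek}. They send $\LL$ to an indeterminate, so they extend to stacks by the localization theorem of \cite{to}. As $r$ grows, the series $\mu_{r}(Z_{S})$ converge $t$-adically without ever reaching their limit. Algebraic series of bounded degree cannot behave in this way.\\

We end with two remarks on the scope of the result. First, the argument compares infinitely many homomorphisms from $R$ to a field. It does not produce a single homomorphism under which $Z_{S}$ becomes irrational. The weakest notion considered in \cite{ll2}, pointwise rationality, is therefore not decided here.

Second, Totaro has shown that the Hilbert schemes of a complex surface with torsion-free cohomology again have torsion-free cohomology \cite{tot}. Over $\mathbb{C}$ our obstruction thus vanishes exactly when the hypothesis of Theorem \ref{ti} fails, and we make no claim about those surfaces. Nor do we treat torsion at the characteristic, for which the analogous invariants are constructed in \cite{ass} under a hypothesis on resolution of singularities. Our results need no such hypothesis.

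\bigskip

\textbf{Conventions and notation:} The field $k$ has exponential characteristic $p$ and algebraic closure $\bar k$, and $\ell$ is a prime different from $p$. A variety is a separated $k$-scheme of finite type. Cohomology is \'etale cohomology over $\bar k$. We fix an isomorphism $\ZZ_{\ell}(1)\simeq\ZZ_{\ell}$ and omit Tate twists from cohomology groups.

\section{Torsion in Hilbert schemes of points}

This section contains the geometric part of the argument. The field $k$ is algebraically closed, and $S$ is a smooth projective connected surface.

\subsection{Tautological classes}

The Hilbert scheme $S^{[n]}$ of subschemes of length $n$ is smooth, projective and connected, of dimension $2n$. Let $\Xi\subset S\times S^{[n]}$ be the universal subscheme, and let $q$ and $\pi$ be the projections of $S\times S^{[n]}$ to $S$ and to $S^{[n]}$. A line bundle $A$ on $S$ gives a vector bundle of rank $n$
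$$A^{[n]}:=\pi_{*}(\mathcal{O}_{\Xi}\otimes q^{*}A).$$
A class $\alpha\in H^{2}(S,\ZZ/\ell^{e})$ gives a class
$$\alpha^{[n]}:=\pi_{*}([\Xi]\cdot q^{*}\alpha)\in H^{2}(S^{[n]},\ZZ/\ell^{e}).$$
If $D\subset S$ is a smooth connected curve, then $D^{[n]}=\Sym^{n}D$ is a smooth subvariety of $S^{[n]}$ of dimension $n$.

\begin{lem}\label{taut}
Let $D\subset S$ be a smooth connected curve and let $n\geq 1$.
\begin{enumerate}
\item The class of $D^{[n]}$ in $H^{2n}(S^{[n]},\QQ_{\ell})$ depends only on the class of $D$ in $H^{2}(S,\QQ_{\ell})$.
\item For $\alpha\in H^{2}(S,\ZZ/\ell^{e})$ we have, in $\ZZ/\ell^{e}$,
$$\int_{D^{[n]}}(\alpha^{[n]})^{n}=\Big(\int_{D}\alpha\Big)^{n}.$$
\end{enumerate}
\end{lem}

\textit{Proof:} $(1)$ The equation of $D$ induces a section of $\mathcal{O}(D)^{[n]}$ whose zero scheme is $D^{[n]}$. This scheme has codimension $n$, so $[D^{[n]}]=c_{n}(\mathcal{O}(D)^{[n]})$. By the Grothendieck--Riemann--Roch theorem,
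$$ch(\mathcal{O}(D)^{[n]})=\pi_{*}\big(ch(\mathcal{O}_{\Xi})\cdot q^{*}(\exp([D])\cdot td(S))\big).$$
The right hand side depends only on the rational class of $D$, and the Chern character determines the rational Chern classes.

$(2)$ As $\Xi$ is flat over $S^{[n]}$, the restriction of $[\Xi]$ to $S\times D^{[n]}$ is the class of the universal divisor $\Xi_{D}\subset D\times D^{[n]}$, pushed forward to $S\times D^{[n]}$. By the projection formula, the restriction of $\alpha^{[n]}$ to $D^{[n]}$ is therefore the image of $\alpha_{|D}$ under the correspondence $\Xi_{D}$.

Put $a=\int_{D}\alpha$. For any point $x\in D$ we have $\alpha_{|D}=a\,[x]$. The image of $[x]$ under $\Xi_{D}$ is the class $\xi$ of the divisor $x+D^{[n-1]}$. Hence $\alpha^{[n]}$ restricts to $a\,\xi$. The covering $D^{n}\rightarrow D^{[n]}$ has degree $n!$ and pulls $\xi$ back to $\sum_{i}pr_{i}^{*}[x]$, whose $n$-th power has degree $n!$. The integer $\int\xi^{n}$ is thus equal to $1$, which gives the formula. \hfill $\Box$

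\subsection{Lifting powers}

The next lemma is classical in topology (see \cite{br}). We include the argument because we need it in \'etale cohomology.

\begin{lem}\label{lift}
Let $Y$ be a variety and let $y\in H^{2}(Y,\ZZ/\ell^{e})$, with $e\geq 1$. Let $n\geq 1$ be divisible by $\ell^{v}$. Then there is a class in $H^{2n}(Y,\ZZ/\ell^{e+v})$ which has the same reduction modulo $\ell$ as $y^{n}$.
\end{lem}

\textit{Proof:} We first show that if $z$ is a class of even degree with coefficients in $\ZZ/\ell^{r}$, $r\geq 1$, then $z^{\ell}$ lifts to $\ZZ/\ell^{r+1}$. The connecting homomorphism $\delta$ of the square-zero extension of rings
$$0\longrightarrow \ZZ/\ell^{r}\longrightarrow \ZZ/\ell^{2r}\longrightarrow \ZZ/\ell^{r}\longrightarrow 0$$
is a derivation of $H^{*}(Y,\ZZ/\ell^{r})$. Since $z$ is central, $\delta(z^{\ell})=\ell\, z^{\ell-1}\delta(z)$. The reduction $\ZZ/\ell^{2r}\rightarrow\ZZ/\ell^{r+1}$ maps this extension to
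$$0\longrightarrow \ZZ/\ell\longrightarrow \ZZ/\ell^{r+1}\longrightarrow \ZZ/\ell^{r}\longrightarrow 0.$$
The obstruction to lifting $z^{\ell}$ is therefore the reduction of $\delta(z^{\ell})$ modulo $\ell$, which is zero.

Now put $z_{0}=y^{n/\ell^{v}}$, and let $z_{j+1}$ be a lift of $z_{j}^{\ell}$ to $\ZZ/\ell^{e+j+1}$. The class $z_{v}$ has the required property. \hfill $\Box$

\subsection{Classes of large order}

\begin{prop}\label{torsion}
Assume that the torsion subgroup of $H^{*}(S,\ZZ_{\ell})$ has exponent $\ell^{e}$, with $e\geq 1$. Let $n\geq 1$ be divisible by $\ell^{v}$. Then $H^{2n}(S^{[n]},\ZZ_{\ell})$ contains an algebraic torsion class of order at least $\ell^{e+v}$.
\end{prop}

\textit{Proof:} The groups $H^{0}$, $H^{1}$ and $H^{4}$ of $S$ are torsion-free. The torsion subgroups of $H^{2}$ and $H^{3}$ are dual to each other by Poincar\'e duality. So $H^{2}(S,\ZZ_{\ell})$ contains an element of order $\ell^{e}$. By the Kummer sequence, $NS(S)\otimes\ZZ_{\ell}$ injects into $H^{2}(S,\ZZ_{\ell})$, and the cokernel is the Tate module of the Brauer group, which is torsion-free. Our element is thus $c_{1}(N)$ for a line bundle $N$.

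The torsion of $H^{2}(S,\ZZ_{\ell})$ is a direct summand killed by $\ell^{e}$, so it injects into
$$H^{2}(S,\ZZ_{\ell})/\ell^{e}\subset H^{2}(S,\ZZ/\ell^{e}).$$
Hence $c_{1}(N)$ still has order $\ell^{e}$ in the last group. Poincar\'e duality with coefficients in $\ZZ/\ell^{e}$ then gives a class $\alpha\in H^{2}(S,\ZZ/\ell^{e})$ with
$$\int_{S}\alpha\cdot c_{1}(N)=1.$$

Choose a line bundle $A$ which is an $\ell$-th power and such that $A$ and $A\otimes N$ are very ample. By Bertini's theorem there are smooth connected curves $D\in|A\otimes N|$ and $D'\in|A|$. They satisfy
$$\int_{D}\alpha\equiv 1,\qquad \int_{D'}\alpha\equiv 0 \pmod{\ell}.$$
Set
$$\tau:=[D^{[n]}]-[D'^{[n]}]\in H^{2n}(S^{[n]},\ZZ_{\ell}).$$
The curves $D$ and $D'$ have the same rational class, so $\tau$ is torsion by Lemma \ref{taut} $(1)$.

By Lemma \ref{lift} there is a class $\beta\in H^{2n}(S^{[n]},\ZZ/\ell^{e+v})$ congruent to $(\alpha^{[n]})^{n}$ modulo $\ell$. Consider the element
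$$\int_{S^{[n]}}\tau\cdot\beta\in\ZZ/\ell^{e+v}.$$
By Lemma \ref{taut} $(2)$ it is congruent to $1^{n}-0^{n}=1$ modulo $\ell$, so it is a unit. It follows that $\ell^{e+v-1}\tau\neq 0$. \hfill $\Box$

\section{Zeta functions in Grothendieck rings}

We now recall the rings which appear in Theorem \ref{ti} and the relation between $Z_{S}$ and Hilbert schemes. We then construct invariants which detect the classes of Proposition \ref{torsion}, and prove the theorem. The field $k$ is again arbitrary.

\subsection{The rings}\label{rings}

We use the conventions of \cite{to}. A \emph{g-equivalence} is a morphism of varieties which is bijective on points with values in every algebraically closed field. The ring $\KV$ is generated by the isomorphism classes of varieties, with the relations $[X\coprod Y]=[X]+[Y]$, and $[X]=[Y]$ for each g-equivalence $X\rightarrow Y$. It is a quotient of the usual Grothendieck ring of varieties, and is equal to it in characteristic zero.

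We write $\KS$ for the Grothendieck ring of special Artin stacks of \cite{to}. These are higher Artin stacks with affine homotopy groups, unipotent in degrees above one, and they include the $1$-stacks of finite type with affine diagonal. All we need about this ring is \cite[Thm. 1.1]{to}, according to which the inclusion of varieties induces an isomorphism
\begin{equation}\label{loc}
\KV\big[\LL^{-1},\{(\LL^{i}-1)^{-1}\}_{i>0}\big]\simeq\KS.
\end{equation}

Let $F^{m}\subset\KV[\LL^{-1}]$ be the subgroup generated by the classes $[X]\LL^{-j}$ with $\dim X-j\leq -m$. The completed Grothendieck ring is
$$\MM:=\varprojlim_{m}\ \KV[\LL^{-1}]/F^{m}.$$
One can also localize or complete the usual Grothendieck ring, as in \cite{ek}. The resulting rings map to $\KS$ and $\MM$, so our results hold for them too.

Finally, let $k$ be perfect. We write $\KM$ for the Grothendieck ring of the additive category of Chow motives with coefficients in $\ZZ[1/p]$. Let $DM$ be Voevodsky's triangulated category of geometric motives with the same coefficients. We use the following two results.

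\begin{enumerate}
\item[(M1)] Each variety $X$ has a motive with compact support $M^{c}(X)\in DM$. It has localization triangles for closed immersions and takes products to tensor products. It is equal to $M(X)$ for $X$ proper, and to $M(X)^{\vee}(d)[2d]$ for $X$ smooth of pure dimension $d$. See \cite{vo} for $p=1$ and \cite[Ch. 5]{ke} in general.
\item[(M2)] The inclusion of Chow motives in $DM$ induces an isomorphism of Grothendieck rings, and the same holds for the subcategories of effective motives. See \cite{bo1} for $p=1$ and \cite{bo2} in general.
\end{enumerate}

They give a ring homomorphism
$$\chi:\KV\longrightarrow\KM,\qquad [X]\longmapsto[M^{c}(X)],$$
which for $p=1$ is that of Gillet and Soul\'e \cite{gs}. Let us check that $\chi$ respects g-equivalences. After stratifying, a g-equivalence becomes a finite flat radicial morphism between smooth connected varieties of the same dimension. Its degree is a power of $p$. Its transposed graph, divided by this degree, is an inverse as a finite correspondence. The two varieties therefore have isomorphic motives, and (M1) gives the claim.

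\subsection{The class of the Hilbert scheme}

The following formula is due to G\"ottsche \cite{go}, who works in characteristic zero. We go through the stratification to confirm that it holds in $\KV$ in every characteristic.

\begin{prop}\label{got}
Let $S$ be a smooth projective surface over an algebraically closed field $k$. Then in $\KV[[t]]$ we have
$$\sum_{n\geq 0}[S^{[n]}]\,t^{n}=\prod_{j\geq 1}Z_{S}(\LL^{j-1}t^{j}).$$
\end{prop}

\textit{Proof:} For a non-empty partition $\nu$, let $m_{j}(\nu)$ be the number of parts equal to $j$, and put
$$|\nu|=\sum_{j}j\,m_{j}(\nu),\qquad d(\nu)=\sum_{j}(j-1)\,m_{j}(\nu).$$
The variety of subschemes of length $m$ of $\mathbb{A}^{2}$ supported at the origin is a disjoint union of cells $\mathbb{A}^{d(\nu)}$, one for each partition $\nu$ of $m$ (see \cite{es}, and \cite{cv} for an arbitrary field).

Cut $S$ into finitely many locally closed pieces, each contained in an open set with \'etale coordinates, and let $S'$ be their disjoint union. On each piece the coordinates trivialize the infinitesimal neighbourhoods of the diagonal. We obtain morphisms
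$$S'\times\mathbb{A}^{d(\nu)}\longrightarrow S^{[|\nu|]}.$$
Taken together, they parametrize each subscheme supported at one point exactly once, over every algebraically closed extension of $k$.

Let $a$ be a finitely supported function from non-empty partitions to non-negative integers. Let $C_{a}$ be the variety of configurations of distinct points of $S'$ labelled by partitions, in which the label $\nu$ occurs $a(\nu)$ times. It is the quotient of an open subset of $\prod_{\nu}S'^{\,a(\nu)}$ by the free action of $\prod_{\nu}\mathfrak{S}_{a(\nu)}$. The trivial bundle with fibre $\prod_{\nu}(\mathbb{A}^{d(\nu)})^{a(\nu)}$ descends to a vector bundle $V_{a}\rightarrow C_{a}$. Taking unions of subschemes with disjoint supports defines a g-equivalence
$$\coprod_{\sum a(\nu)|\nu|=n}V_{a}\longrightarrow S^{[n]}.$$

Put $b_{j}(a)=\sum_{\nu}a(\nu)m_{j}(\nu)$. The rank of $V_{a}$ is $\sum_{j}(j-1)b_{j}(a)$. Fix a sequence $(b_{j})$, and send a configuration of points $x$ with labels $\nu_{x}$ to the sequence of zero-cycles $\big(\sum_{x}m_{j}(\nu_{x})\,x\big)_{j}$. This defines a second g-equivalence
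$$\coprod_{a\,:\ b_{j}(a)=b_{j}\ \forall j}C_{a}\longrightarrow\prod_{j}\Sym^{b_{j}}S.$$
Combining the two we find
$$[S^{[n]}]=\sum_{\sum jb_{j}=n}\ \prod_{j}\LL^{(j-1)b_{j}}\,[\Sym^{b_{j}}S],$$
which is the formula. \hfill $\Box$

\subsection{Invariants which see torsion}

Every perfect complex $E$ of $\ZZ_{\ell}$-modules is isomorphic, in the derived category, to a finite sum
$$E\simeq\bigoplus_{i}\ZZ_{\ell}[-i]^{\,b_{i}}\ \oplus\ \bigoplus_{i}\bigoplus_{s\geq 1}(\ZZ/\ell^{s})[-i]^{\,c_{i,s}}.$$
The integers $b_{i}$ and $c_{i,s}$ are determined by the cohomology of $E$.

\begin{df}\label{mu}
For $r\in\{1,2,\dots\}\cup\{\infty\}$ we set
$$\mu_{r}(E):=\sum_{i}b_{i}(-u)^{i}+(1-u^{-1})\sum_{i}\sum_{s\geq r}c_{i,s}(-u)^{i}\in\ZZ[u,u^{-1}].$$
For $r=\infty$ the second term is zero.
\end{df}

This is the Poincar\'e polynomial, with signs, of the $r$-th page of the Bockstein spectral sequence. It is additive for direct sums. It is multiplicative for derived tensor products, because
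$$\ZZ/\ell^{s}\otimes^{L}\ZZ/\ell^{s'}\simeq\ZZ/\ell^{m}\oplus(\ZZ/\ell^{m})[1],\qquad m=\min(s,s').$$
The dual of $\ZZ/\ell^{s}$ is $(\ZZ/\ell^{s})[-1]$, so passing to the dual complex replaces $u$ by $u^{-1}$.

From now on $F$ denotes the field $\QQ((u^{-1}))$.

\begin{prop}\label{inv}
Let $R$ be one of $\KV$, $\KS$, $\MM$ and, for $k$ perfect, $\KM$. There are ring homomorphisms $\mu_{r}:R\rightarrow F$, for $1\leq r\leq\infty$, compatible with the maps $\KV\rightarrow R$ and with extension of scalars to $\bar k$, which have the following properties.
\begin{enumerate}
\item For $X$ smooth and projective, $\mu_{r}([X])=\mu_{r}(R\Gamma(X_{\bar k},\ZZ_{\ell}))$. In particular $\mu_{r}(\LL)=u^{2}$.
\item If $R$ is not the completed ring and $x\in R$, then $\mu_{r}(x)=\mu_{\infty}(x)$ for all large $r$.
\item In all cases, if $x\in R$ and $\mu_{\infty}(x)\neq 0$, then $\mu_{r}(x)\neq 0$ for all large $r$.
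\end{enumerate}
\end{prop}

\textit{Proof:} We define the $\mu_{r}$ after extending scalars, so we may assume that $k=\bar k$. By the K\"unneth formula and Poincar\'e duality, the cycle class of a correspondence between smooth projective varieties is a morphism between their complexes $R\Gamma(-,\ZZ_{\ell})$ in the derived category. Idempotents split there, and $p$ is invertible in $\ZZ_{\ell}$. Thus $R\Gamma$ extends to an additive tensor functor from Chow motives to perfect complexes. Definition \ref{mu} then gives ring homomorphisms $\KM\rightarrow\ZZ[u,u^{-1}]$, and we compose them with $\chi$ to define $\mu_{r}$ on $\KV$.

Property $(1)$ holds by construction. Property $(2)$ holds for these two rings because the torsion in the cohomology of a perfect complex has finite exponent.

The elements $u^{2}$ and $u^{2i}-1$ are invertible in $F$. By (\ref{loc}), each $\mu_{r}$ therefore extends uniquely to $\KS$, and $(2)$ remains true there.

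For the completion, we claim that $\mu_{r}([X])$ has degree at most $2\dim X$. By stratifying, we may assume that $X$ is smooth of pure dimension $d$. By (M2), the class of $M(X)$ is an integral combination of summands of motives of smooth projective varieties. The cohomology of such a summand is zero in negative degrees and torsion-free in degree zero. So $\mu_{r}([M(X)])\in\ZZ[u]$, and (M1) gives $\mu_{r}([X])\in u^{2d}\ZZ[u^{-1}]$, as claimed.

It follows that $\mu_{r}(F^{m})\subset u^{-2m}\ZZ[u^{-1}]$ for all $r$, so that $\mu_{r}$ extends by continuity to $\MM$. Moreover, for $x\in\MM$, a given coefficient of the series $\mu_{r}(x)$ can be computed, for all $r$ at once, from one approximation of $x$ in $\KV[\LL^{-1}]$. For large $r$ it therefore equals the corresponding coefficient of $\mu_{\infty}(x)$. This proves $(3)$ for $\MM$. For the other rings $(3)$ follows from $(2)$. \hfill $\Box$\\

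The homomorphism $\mu_{\infty}$ is the usual virtual Poincar\'e series. Our rings may have zero divisors, so an algebraic equation carries information only under some non-degeneracy condition. We use a weak one.

\begin{df}\label{alg}
Let $R$ be as above and let $f=\sum a_{n}t^{n}\in R[[t]]$.
\begin{enumerate}
\item The series $f$ is \emph{algebraic} if $\Phi(t,f)=0$ for some $\Phi\in R[t,y]$ with $\mu_{\infty}(\Phi)\neq 0$.
\item The series $f$ is \emph{determinantally rational} if there are integers $m\geq 1$ and $n\geq 0$ such that the Hankel determinants $H^{m}_{i}:=\det(a_{i+j+j'})_{0\leq j,j'<m}$ vanish for all $i\geq n$.
\end{enumerate}
\end{df}

The condition on $\Phi$ holds as soon as one of its coefficients is a unit. In particular, if $Bf=A$ with $A,B\in R[t]$ and $B(0)=1$, then $f$ is algebraic. The irrationality statement of Theorem \ref{ti} is thus contained in the following result.

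\begin{thm}\label{t1}
Let $S$ and $R$ be as in Theorem \ref{ti}. Then $Z_{S}\in R[[t]]$ is neither algebraic nor determinantally rational.
\end{thm}

\subsection{Proof of Theorem \ref{t1}}

Say that a series $g\in F[[t]]$ has \emph{complexity at most $D$} if $\Phi(t,g)=0$ for a non-zero $\Phi\in F[t,y]$ of degree at most $D$ in each variable. We begin with two elementary lemmas.

\begin{lem}\label{contact}
If $g_{1}$ and $g_{2}$ are distinct series of complexity at most $D$, then $g_{2}-g_{1}$ vanishes to order at most $2D^{2}$ at $t=0$.
\end{lem}

\textit{Proof:} Let $\Phi_{1}$ and $\Phi_{2}$ be equations for $g_{1}$ and $g_{2}$. They have positive degree in $y$. Form the resultant
$$G(t,z):=\mathrm{Res}_{y}\big(\Phi_{1}(t,y),\Phi_{2}(t,y+z)\big)\in F[t,z].$$
It is a non-zero polynomial whose roots in $z$ are the differences between a root of $\Phi_{2}$ and a root of $\Phi_{1}$. Its degree in $t$ is at most $2D^{2}$. The series $h=g_{2}-g_{1}$ is a non-zero root. After dividing $G$ by a power of $z$ we may assume that $G(t,0)\neq 0$, and we still have $G(t,h)=0$. Then $h$ divides $G(t,0)$ in $F[[t]]$, which gives the bound. \hfill $\Box$\\

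The second lemma is the classical Hankel criterion, with a bound on the degrees.

\begin{lem}\label{hankel}
Let $g=\sum a_{i}t^{i}\in F[[t]]$, and assume that $H^{m}_{i}=0$ for all $i\geq n$. Then $Bg=A$ for polynomials $A$ and $B\neq 0$ of degree less than $n+m$. In particular $g$ has complexity at most $n+m$.
\end{lem}

\textit{Proof:} We use induction on $m$. For $m=1$ the series is a polynomial of degree less than $n$. For $m\geq 2$, with the convention $H^{0}_{i}=1$, the Desnanot--Jacobi identity gives
$$H^{m-1}_{i}H^{m-1}_{i+2}-(H^{m-1}_{i+1})^{2}=H^{m}_{i}H^{m-2}_{i+2}=0\qquad(i\geq n).$$
So either $H^{m-1}_{i}=0$ for all $i\geq n+1$, or $H^{m-1}_{i}\neq 0$ for all $i\geq n$. In the first case the induction hypothesis applies.

In the second case consider the vectors $(a_{i},\dots,a_{i+m-1})\in F^{m}$ for $i\geq n$. Any $m-1$ consecutive ones are independent, and any $m$ consecutive ones are dependent. They therefore all lie in one hyperplane, say $\sum_{j=0}^{m-1}\lambda_{j}a_{i+j}=0$. We take $B=\sum_{j}\lambda_{j}t^{m-1-j}$. \hfill $\Box$\\

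These lemmas give the following criterion.

\begin{lem}\label{crit}
Let $f\in\KV[[t]]$, and assume that $\mu_{r}(f)\neq\mu_{\infty}(f)$ for every finite $r$. Then, for each ring $R$ of Proposition \ref{inv}, the image of $f$ in $R[[t]]$ is neither algebraic nor determinantally rational.
\end{lem}

\textit{Proof:} Write $f_{r}=\mu_{r}(f)$, and suppose that the conclusion fails. We claim that there is an integer $D$ such that $f_{\infty}$, and $f_{r}$ for all large $r$, have complexity at most $D$.

If $\Phi(t,f)=0$ with $\mu_{\infty}(\Phi)\neq 0$, then $f_{r}$ is a root of $\mu_{r}(\Phi)$. This polynomial is non-zero for large $r$ by Proposition \ref{inv} $(3)$, and its degrees are at most those of $\Phi$. If instead $f$ is determinantally rational, then so are all the $f_{r}$, with the same $m$ and $n$, and Lemma \ref{hankel} applies. This proves the claim.

Now apply Proposition \ref{inv} $(2)$ to the first $2D^{2}+1$ coefficients of $f$, which lie in $\KV$. For large $r$ we obtain
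$$f_{r}\equiv f_{\infty}\pmod{t^{2D^{2}+1}}.$$
By Lemma \ref{contact} this forces $f_{r}=f_{\infty}$, contrary to the hypothesis. \hfill $\Box$\\

It remains to check that the criterion applies to our surfaces.

\begin{lem}\label{diff}
Let $S$ be as in Theorem \ref{ti}. Then $\mu_{r}(Z_{S})\neq\mu_{\infty}(Z_{S})$ for every finite $r$.
\end{lem}

\textit{Proof:} Symmetric powers commute with extension of the base field, so we may assume that $k=\bar k$. Suppose that $\mu_{r}(Z_{S})=\mu_{\infty}(Z_{S})$. Both homomorphisms send $\LL$ to $u^{2}$, so Proposition \ref{got} gives $\mu_{r}([S^{[n]}])=\mu_{\infty}([S^{[n]}])$ for all $n$. As $S^{[n]}$ is smooth and projective, Proposition \ref{inv} $(1)$ turns this into
$$\sum_{i}\Big(\sum_{s\geq r}c_{i,s}\Big)(-u)^{i}=0,$$
where $c_{i,s}\geq 0$ is the number of summands $\ZZ/\ell^{s}$ of $H^{i}(S^{[n]},\ZZ_{\ell})$. All the torsion in the cohomology of $S^{[n]}$ is therefore killed by $\ell^{r-1}$. For $n=\ell^{r}$ this contradicts Proposition \ref{torsion}. \hfill $\Box$\\

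Lemmas \ref{crit} and \ref{diff} together prove Theorem \ref{t1}.

\subsection{Examples and consequences}\label{examples}

We first exhibit a suitable surface over each field. This completes the proof of Theorem \ref{ti}.\\

\textit{Characteristic different from $2$:} Let $E$ be the elliptic curve $y^{2}=x^{3}-x$, and let $a\in E(k)$ be a point of order two. Let $S$ be the quotient of $E\times E$ by the free involution $(P,Q)\mapsto(P+a,-Q)$. Taking invariants shows that $b_{1}(S)=2$. The fibration $S\rightarrow E/\langle a\rangle$ has the section $Q=0$, and its monodromy is trivial on $H^{1}(E,\ZZ/2)$. By the Leray spectral sequence, $H^{1}(S_{\bar k},\ZZ/2)$ has dimension $4$. So $H^{2}(S_{\bar k},\ZZ_{2})$ has non-zero torsion. Note that with rational coefficients the motive of $S$ is that of $E\times\mathbb{P}^{1}$.\\

\textit{Characteristic different from $5$:} Let $S$ be the Godeaux surface, the quotient of the quintic $x_{1}^{5}+\dots+x_{4}^{5}=0$ in $\mathbb{P}^{3}$ by the free action $x_{i}\mapsto\zeta^{i}x_{i}$ of the group scheme of fifth roots of unity. Then $b_{1}(S)=0$ and $H^{1}(S_{\bar k},\ZZ/5)\neq 0$. So $H^{2}(S_{\bar k},\ZZ_{5})$ has non-zero torsion.\\

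In the two uncompleted rings, the proof rules out any recursion which expresses all the symmetric powers polynomially in finitely many classes.

\begin{cor}\label{fg}
Let $S$ be as in Theorem \ref{ti}, and let $R$ be $\KS$ or, for $k$ perfect, $\KM$. No finitely generated subalgebra of $R\otimes\QQ$ contains all the classes $[\Sym^{n}S]$.
\end{cor}

\textit{Proof:} By Proposition \ref{inv} $(2)$, the homomorphisms $\mu_{r}$ and $\mu_{\infty}$ agree on such a subalgebra for large $r$. This contradicts Lemma \ref{diff}. \hfill $\Box$\\

Finally, the theorem spreads to higher dimensions.

\begin{cor}\label{higher}
Let $S$ be as in Theorem \ref{ti}. Let $X$ be a quasi-projective variety such that $[X]=P(\LL)[S]+Q(\LL)$ in $\KV$, where $P$ and $Q$ are integral polynomials and $P\neq 0$. Then the conclusion of Theorem \ref{t1} holds for $Z_{X}$. This applies to $S\times\mathbb{P}^{m}$ for all $m\geq 0$, and to the rational variety obtained by blowing up $\mathbb{P}^{N}$, $N\geq 4$, along an embedded copy of $S$.
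\end{cor}

\textit{Proof:} By Lemma \ref{crit} it is enough to show that $\mu_{r}(Z_{X})\neq\mu_{\infty}(Z_{X})$ for finite $r$, and for this we may assume that $k=\bar k$. The map $[Y]\mapsto Z_{Y}$ is a homomorphism from the additive group of $\KV$ to $1+t\,\KV[[t]]$, and $Z_{Y\times\mathbb{A}^{1}}(t)=Z_{Y}(\LL t)$ by a lemma of Totaro (see \cite{go}, and \cite[Ch. 7]{mu} for arbitrary characteristic).

By Lemma \ref{diff} we can write
$$h(t):=\frac{\mu_{r}(Z_{S})}{\mu_{\infty}(Z_{S})}=1+c\,t^{n}+\cdots,\qquad c\neq 0,\ n\geq 1.$$
If $P(x)=\sum_{i}p_{i}x^{i}$, we obtain
$$\frac{\mu_{r}(Z_{X})}{\mu_{\infty}(Z_{X})}=\prod_{i}h(u^{2i}t)^{p_{i}}=1+c\,P(u^{2n})\,t^{n}+\cdots.$$
This is different from $1$, since $P(u^{2n})\neq 0$. \hfill $\Box$

\end{document}
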